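\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}

\title{Embeddings of graphs in few spanning trees with a nearly optimal distortion exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{problem}{\bf Problem}

\begin{document}

\maketitle

\begin{abstract}
A system of spanning trees represents a graph metric with distortion $\alpha$ if every distance is preserved, up to a factor $\alpha$, in one of the trees. We study the distortion that can be guaranteed with a fixed number $k$ of trees. We prove that every connected $n$-vertex graph with positive edge-weights embeds in a system of $k$ of its spanning trees with distortion ${\cal O}_k(n^{{\cal O}(\log^6 k/k^2)})$. The best previous bound was $\tilde{\cal O}(n^{1/k})$. Distortion $\Omega_k(n^{1/(k-1)^2})$ is known to be necessary, even if the trees need not be subgraphs. Hence, the optimal exponent for spanning trees is $k^{-2+o(1)}$, as it was recently shown to be for arbitrary dominating trees.

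Our main tool is a new decomposition theorem. For any $r$, every unweighted graph can be partitioned into connected subgraphs of diameter $r \cdot n^{o(1)}$ so that any two vertices at distance at most $r$ lie in the same part or in two adjacent parts.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many distance problems are easy on a tree, and remain tractable on a small system of trees. For instance, Ducoffe~\cite{Duc20} proved that, for every fixed $k$, all eccentricities can be computed in almost linear time from an isometric embedding in a system of $k$ trees. He singled out systems of {\em spanning} trees, whose paths are actual routes in the graph. They are also known as collective tree spanners~\cite{DYL06} or spanning tree covers~\cite{GKR04}. An isometric embedding may require a linear number of spanning trees, as complete graphs show. This paper is about how well a {\em fixed} number of them can represent an arbitrary graph.

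Let $G=(V,E,w)$ be a connected graph with positive edge-weights, and let $d_G$ be its shortest-path distance. We say that $G$ {\em embeds in} its spanning trees $T_1,\ldots,T_k$ {\em with distortion} $\alpha$ if
$$\forall x,y \in V, \quad \min_{1 \leq j \leq k} d_{T_j}(x,y) \leq \alpha \cdot d_G(x,y).$$
The inequalities $d_{T_j} \geq d_G$ always hold. More generally, a weighted tree containing $V$ is called {\em dominating} if it satisfies this last inequality, whether or not it is a subgraph of $G$.

\medskip
{\bf Related work and Definitions.}
With one tree, the worst-case distortion is $\Theta(n)$~\cite{RR98}. Bartal, Fandina and Neiman~\cite{BFN22} obtained distortion $\tilde{\cal O}(n^{1/k})$ with $k$ dominating trees. The Ramsey spanning trees of Abraham et al.~\cite{ACEFN20} give the same exponent with spanning trees. In both constructions every vertex has one tree that preserves all of its distances, and under this stronger requirement the exponent $1/k$ is optimal~\cite{BFN22}.

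Without that requirement, the first polynomial lower bound is due to Chen, Tan and Xu~\cite{CTX26}. Chen, Huang, Tan and Xu~\cite{CHTX26} raised it to $\Omega_k(n^{1/(k-1)^2})$. Then Petruschka, Petruschka and Tzalik~\cite{PPT26} showed that $k$ dominating trees achieve distortion $n^{{\cal O}(1/k^2)}\log n$. Their trees are assembled from disjoint copies of ${\Theta}(k^2)$ Ramsey trees, and every point is sent to a copy of its own choice. A subgraph cannot be built that way, since a vertex may have to follow the choice of all the paths that go through it. To our knowledge, $\tilde{\cal O}(n^{1/k})$ has remained the best bound for spanning trees. For the opposite regime, with polynomially many spanning trees, we refer to~\cite{ACEFN20,ES26}.

A {\em clustering} of an unweighted graph $H$ is a partition ${\cal C}$ of $V(H)$ into {\em cells} that induce connected subgraphs. Its {\em diameter} is the largest diameter of these induced subgraphs. The {\em quotient} $H/{\cal C}$ is obtained by contracting every cell. Two cells {\em touch} if they are equal or adjacent. We call ${\cal C}$ {\em $r$-touching} if any two vertices at distance at most $r$ lie in touching cells. The sparse and scattering partitions of~\cite{BDRRS12,Fil20} bound the number of cells met by a small ball or by a short path, but they do not ask for these cells to be pairwise adjacent.

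\medskip
{\bf Problem considered.} We address the following question.

\begin{center}
\fbox{\begin{minipage}{.95\linewidth}
\begin{problem}[\textsc{Spanning-Tree Exponent}]\label{prob:exp}
Determine the infimum $\theta(k)$ of all $\theta$ such that every connected weighted $n$-vertex graph embeds in $k$ spanning trees with distortion ${\cal O}(n^{\theta})$.
\end{problem}
\end{minipage}}
\end{center}

The results above give $1/(k-1)^2 \leq \theta(k) \leq 1/k$ for $k \geq 3$.

\medskip
{\bf Our contributions.} We close this gap up to a polylogarithmic factor in $k$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $k \geq 2$, every connected weighted $n$-vertex graph embeds in $k$ spanning trees with distortion ${\cal O}_k(n^{C\log^6 k/k^2})$. Consequently, $\theta(k) = k^{-2+o(1)}$.
\end{theorem}

In Sec.~\ref{sec:red}, we reduce the problem to unweighted graphs, and the construction of a tree to that of nested clusterings. In Sec.~\ref{sec:touch}, we prove that touching clusterings of small diameter always exist (Theorem~\ref{thm:touch}). They remove the obstacle mentioned above: two nearby cells can be joined by an edge, without a path through a third cell.

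Sec.~\ref{sec:main} contains the construction. With about $m$ trees at hand, we split the graph into {\em territories}. Inside a territory, most trees are good for any given pair of vertices. The part of a territory where $m$ trees fail together is an $n^{-1/m}$ fraction of it, and it is moved to new territories. This can only happen $m$ times around any vertex. For the pairs that lie in two different territories, one side attaches itself to the other in a few trees. This asymmetry between the two sides comes from~\cite{PPT26}. The main difficulty here is to reuse the same trees at all distance scales without breaking the paths that are needed at the larger scales.

Apart from the lower bound of~\cite{CHTX26}, the proof is self-contained. Logarithms are in base two.

\section{Reductions}\label{sec:red}

Our first reduction is the usual separation of weight scales.

\begin{lemma}\label{lem:weights}
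Suppose that every connected unweighted graph with at most $N$ vertices embeds in $k$ spanning trees with distortion $\alpha(N)$. Then every connected weighted graph with $n \geq 2$ vertices embeds in $2k$ spanning trees with distortion $2\alpha(n^4)+1$.
\end{lemma}

\begin{proof}
For an integer $p$, let $G_p$ be obtained by deleting the edges of weight more than $n^{p+1}$, contracting those of weight at most $n^{p-1}$, and discarding loops. Replace every remaining edge $e$ by a path of $\lceil w(e)/n^{p-1} \rceil \leq 2w(e)/n^{p-1}$ unit edges. The resulting graph has at most $n^4$ vertices, and we apply the hypothesis to each of its components. Keeping the edges of $G_p$ whose path is entirely used, we get spanning forests $F_{p,1},\ldots,F_{p,k}$ of $G_p$, with the same components as $G_p$.

When $p$ ranges over the integers of a given parity, the intervals $(n^{p-1},n^{p+1}]$ partition the weights. So, for each $j$ and each parity, the union of the forests $F_{p,j}$ is a spanning tree of $G$. Let $n^p \leq d_G(x,y) < n^{p+1}$. Some $F_{p,j}$ joins the images of $x$ and $y$ by a path of weight at most $2\alpha(n^4)d_G(x,y)$. The $xy$-path in the corresponding spanning tree consists of this path and of fewer than $n$ contracted edges. The latter have total weight at most $n^p \leq d_G(x,y)$.
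\end{proof}

From now on, all graphs are unweighted. The next lemma turns nested clusterings into a spanning tree. It follows the top-down scheme of Busch et al.~\cite{BDRRS12}, see also~\cite{CCLST25}, in which every cell is crossed by a single shortest path. We assume nothing about the number of cells met by a ball. Instead, we schedule the paths by an argument in the style of Luby~\cite{Lub86}.

\begin{lemma}\label{lem:tree}
Let $G$ be a connected graph with $n \geq 4$ vertices. Let ${\cal P}_1,\ldots,{\cal P}_S$ be clusterings of $G$, each refining the previous one, of diameters at most $\delta_1 \geq \ldots \geq \delta_S \geq 1$. There is a spanning tree $T$ such that $d_T(x,y) \leq \delta_i(\log n)^{{\cal O}(S)}$ whenever $x$ and $y$ lie in the same cell of ${\cal P}_i$.
\end{lemma}

\begin{proof}
Let ${\cal P}_0 = \{V\}$ and $\delta_0 = n$, and let ${\cal P}_{S+1}$ be the partition into singletons. We fix a root, and we gradually give a parent to every other vertex. A vertex is {\em settled} if it is the root or it has a parent. We process the levels $i=0,1,\ldots,S$ in this order, with the following invariant before level $i$. For each $U \in {\cal P}_i$, the set $R(U)$ of settled vertices of $U$ is nonempty. Moreover, it lies on one path that consists of parent edges, and that is a shortest path of $G[U']$ for some $U' \supseteq U$. In particular, any two vertices of $R(U)$ are joined by at most $\delta_i$ parent edges.

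Let $U \in {\cal P}_i$. Its {\em children} are the cells of ${\cal P}_{i+1}$ that it contains. A child is {\em claimed} once it contains a settled vertex. For every unclaimed child, fix a shortest path in $G[U]$ from one of its vertices to $R(U)$. As long as this child is unclaimed, its {\em live path} is the longest initial segment of the fixed path that avoids all claimed children. In one {\em round}, we choose some live paths, no two of which meet a common child. Every vertex on them receives as its parent the next vertex of the fixed path. We repeat until all children are claimed. A newly claimed child meets only one chosen path, and it is avoided in the later rounds. So, the invariant is preserved.

We show that $N = {\cal O}(\log^2 n)$ rounds suffice. For an initial segment $Q$ of a live path, let its {\em degree} be the number of live paths that share a child with $Q$. Degrees never increase. Suppose that they are all at most $d$. Pick every live path independently with probability $1/(4d)$, and choose those picked paths that share no child with another picked path. Let $Q$ have degree more than $d/2$, and let $P$ be a live path sharing a child with $Q$. With probability at least $\frac 1 {4d}(1-\frac{2d}{4d}) = \frac 1 {8d}$, the path $P$ is picked, and no other path sharing a child with $P$ or $Q$ is. These events are disjoint for different $P$. Therefore, with probability at least $1/16$, a child met by $Q$ becomes claimed, and then $Q$ is no longer a segment of a live path. There are at most $n^2$ segments. So, some ${\cal O}(\log n)$ rounds bring all degrees down to $d/2$. After ${\cal O}(\log n)$ such halvings, no live path remains.

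At the end, every vertex is settled. We claim that from any vertex of $U \in {\cal P}_i$, we reach $R(U)$ by following at most $f_i$ parent edges, where $f_{S+1}=0$ and $f_i = (N+1)f_{i+1} + N\delta_i$. Indeed, from a vertex of a child $C$ we reach $R(C)$ within $f_{i+1}$ edges. If $C$ was claimed from the start, we are in $R(U)$. Otherwise, at most $\delta_i$ more edges lead to a child that was claimed before $C$. For $i=0$, the claim shows that the parent edges form a spanning tree $T$. For $i \geq 1$, two vertices of $U$ are at distance at most $2f_i+\delta_i \leq \delta_i(\log n)^{{\cal O}(S)}$ in $T$.
\end{proof}

\section{Touching clusterings}\label{sec:touch}

We prove the following decomposition theorem, which may have other uses.

\begin{theorem}\label{thm:touch}
Let $q,r \geq 1$ and $n \geq 4$ be integers. Every graph with at most $n$ vertices has an $r$-touching clustering of diameter at most $r \cdot n^{1/q}(\log n)^{{\cal O}(q^2)}$ whose quotient is $q$-colorable.
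\end{theorem}

We need two lemmas. The first one collects standard properties of the exponential shifts of Miller et al.~\cite{MPX13,MPVX15}.

\begin{lemma}\label{lem:mpx}
Let $H$ be a nonempty graph with at most $n$ vertices, let $r \geq 1$ and let $0 < \varepsilon < 1$.
\begin{enumerate}[label=(\alph*)]
\item There are vertex-sets, pairwise at distance more than $r$, that induce connected subgraphs of diameter ${\cal O}(r\log n/\varepsilon)$ and leave fewer than $\varepsilon|V(H)|$ vertices uncovered.
\item There is a clustering of diameter ${\cal O}(r\log n)$ such that every ball of radius $r$ meets ${\cal O}(\log n)$ cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the vertices $c$ independent exponential variables $\xi_c$ of rate $\beta$, and let $f_c(v) = \xi_c - d_H(c,v)$. With probability at least $9/10$, all the $\xi_c$ are in ${\cal O}(\log n/\beta)$. For a fixed $v$, more than $t$ of the values $f_c(v)$ are within $\gamma$ of the largest one with probability at most $(1-e^{-\beta\gamma})^t$. To see this, condition on the $(t+1)^{th}$ largest value and use memorylessness.

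For (a), take $\beta = \varepsilon/(2r)$, and let $W_c$ contain every $v$ such that $f_c(v) > f_{c'}(v)+r$ for all $c' \neq c$. If $v \in W_c$, then $d_H(c,v) \leq \xi_c$ and all shortest $vc$-paths lie in $W_c$. Two different sets are at distance more than $r$, because each $f_c$ is $1$-Lipschitz. A vertex is uncovered with probability at most $\varepsilon/2$, and we conclude by Markov's inequality.

For (b), take $\beta = 1/r$, and assign $v$ to the $c$ that maximizes $f_c(v)$. The diameter is bounded in the same way. If the cell of $c$ meets the ball of radius $r$ around $v$, then $f_c(v)$ is within $2r$ of the largest value. We conclude by a union bound, with $t = {\cal O}(\log n)$.
\end{proof}

The second lemma removes well-separated pieces from a graph, while short distances in the remainder are roughly preserved.

\begin{lemma}\label{lem:peel}
Let $H$ be a nonempty graph with at most $n$ vertices, and let $\ell = \lfloor \log n \rfloor+1$. For every integer $r \geq 1$ and $0<\varepsilon<1$, there is a set $O$ of fewer than $\varepsilon|V(H)|$ vertices such that:
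\begin{enumerate}[label=(\alph*)]
\item the components of $H \setminus O$ have diameter ${\cal O}(r\ell^2/\varepsilon)$, and they are pairwise at distance more than $2r$ in $H$;
\item any two vertices of $O$ at distance at most $r$ in $H$ are at distance at most $4\ell^2r$ in $H[O]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mpx}(a) with separation $4\ell r$. Let $W$ be the union of the resulting sets, let $h(v) = d_H(v,W)$, and let $F$ be a breadth-first search forest rooted at $W$. We start from $O = \{v \mid h(v) \geq \ell r\}$. While some pair $x,y$ violates (b), we add to $O$ a shortest $xy$-path of $H$, together with all descendants in $F$ of its vertices. This process ends, and then (b) holds.

The following invariant holds throughout: {\em if $v \in O$ and $h(v) \leq (\ell-i)r$ for an integer $i \geq 0$, then the ball of radius $i(\ell+1)r$ around $v$ in $H[O]$ has at least $2^i$ vertices.} This is trivial for $i=0$, which is the only case at the start. Let $v$ be added for the pair $x,y$, and let $i \geq 1$ and $h(v) \leq (\ell-i)r$. Then $v$ is equal to, or a descendant of, a vertex $u$ of the $xy$-path. We have $h(u) \leq h(v)$, and so $h(x),h(y) \leq (\ell-i+1)r$. Before the addition, the balls of radius $(i-1)(\ell+1)r$ around $x$ and $y$ in $H[O]$ had at least $2^{i-1}$ vertices each. They were disjoint, since $x,y$ violated (b). After the addition, $v$ is within distance $\ell r + r$ of both $x$ and $y$ in $H[O]$. This proves the invariant.

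As $2^\ell > n$, the invariant for $i=\ell$ shows that $O$ never meets $W$. This bounds $|O|$. Moreover, $O$ is closed under taking descendants. So, every vertex outside $O$ is joined to $W$ by a path of length less than $\ell r$ that avoids $O$. Hence, the components of $H \setminus O$ are the sets given by Lemma~\ref{lem:mpx}(a), each enlarged by less than $\ell r$. This implies (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:touch}]
We first construct, by induction on $t \leq q$, an $r$-touching clustering with a $t$-colorable quotient for every graph $H$ with at most $n^{t/q}$ vertices. Apply Lemma~\ref{lem:peel} with $\varepsilon = n^{-1/q}$. The components of $H \setminus O$ become cells, all with color $t$. If $t=1$, then $O$ is empty and we are done.

Otherwise, take a breadth-first search forest rooted at $V(H) \setminus O$, and restrict it to the vertices at depth between $1$ and $r$. We obtain disjoint subtrees of $H[O]$, of diameter at most $2r-2$, that we call {\em tufts}. Let $H'$ be obtained from $H[O]$ by contracting every tuft. By induction, $H'$ has a $4\ell^2r$-touching clustering with a $(t-1)$-colorable quotient. The preimages of its cells are our remaining cells.

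Let $d_H(x,y) \leq r$. If $x,y \notin O$, then they lie in the same cell. If $x,y \in O$, then their cells touch by Lemma~\ref{lem:peel}(b). If $x \in O$ and $y \notin O$, then the cell of $y$ is the only component of $H \setminus O$ within distance $r$ of $x$. So, the tuft of $x$ is adjacent to it, and this tuft is contained in the cell of $x$.

Let $D_t(r)$ denote one plus the largest diameter obtained in this way. We have
$$D_t(r) \leq \max\{ {\cal O}(r\ell^2n^{1/q}), \ 2r \cdot D_{t-1}(4\ell^2r) \}.$$
Hence $D_q(r) \leq n^{1/q}(\log n)^{{\cal O}(q^2)}$ when $r = {\cal O}(\log n)$. For a general $r$, we first contract the cells given by Lemma~\ref{lem:mpx}(b). Two vertices at distance at most $r$ are now at distance ${\cal O}(\log n)$. We apply the previous case to the quotient, and we take preimages. This multiplies the diameter bound by ${\cal O}(r\log n)$.
\end{proof}

\section{Systems of spanning trees}\label{sec:main}

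The main result of this section is the unweighted version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:unweighted}
For every integer $m \geq 2$, every connected unweighted $n$-vertex graph $G=(V,E)$ embeds in ${\cal O}(m\log^3 m)$ spanning trees with distortion ${\cal O}_m(n^{8/m^2})$.
\end{theorem}

We first fix some numbers that only depend on $m$. Let $S = 2^\lambda-1$ be the least number of this form with $S \geq m^2$, and set
$$M = S(m+2), \qquad q = 4M(m+2)m^2, \qquad s = \lfloor \log(Sq) \rfloor + 1.$$
A {\em type} is a triple $(h,\beta,\epsilon)$, where $0 \leq h < \lambda$, where $\beta$ is a bit position in the binary expansion of the integers $0,\ldots,M$, and where $\epsilon \in \{0,1\}$. Each type has $9(m+1)s$ {\em indices} of its own, and we will build one tree per index. The total number of indices is $k = {\cal O}(m\log^3 m)$.

The construction runs in $M$ {\em steps}, from large distances to small ones. They are grouped in $S$ {\em phases} of $m+2$ consecutive steps. For $1 \leq a \leq S$, let $2^h$ be the largest power of two that divides $a$. The {\em window} $W_a = \{a,\ldots,a+2^h-1\}$ is a set of phases, of {\em height} $h$. We write $a^- = a-2^h$. Windows have two properties:
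\begin{enumerate}[label=(W\arabic*),leftmargin=*]
\item if $a<b$ and $W_a,W_b$ have the same height, then every phase in $W_a$ is smaller than $b^-$;
\item if $1 \leq \sigma \leq i \leq S$, then there is an $a$ such that $a^- < \sigma \leq a$ and $i \in W_a$.
\end{enumerate}
For (W2), let $h$ be the highest bit at which $\sigma-1$ and $i$ differ, and clear the bits of $i$ below $h$.

\begin{proof}[Proof of Theorem~\ref{thm:unweighted}]
Any spanning tree has distortion less than $n$. So, we may assume that $n$ is large in terms of $m$. Let
$$\Lambda = (2n)^{1/m^2}, \qquad \Gamma = n^{2/q}, \qquad R = (3\Gamma)^M, \qquad A = \lceil 4R \rceil.$$
By the choice of $q$, we have $A^{m+2} \leq \Lambda$. The diameter in Theorem~\ref{thm:touch} is at most $r\Gamma$.

\medskip
{\bf Part 1. Nested cells.} Every step $\tau$ has a radius $\rho_\tau$. We set $\rho_M = 1$. For $\tau<M$, we set $\rho_\tau = \lceil \Lambda^3 \rceil\rho_{\tau+1}$ if $\tau$ is the last step of a phase, and $\rho_\tau = A\rho_{\tau+1}$ otherwise. Let ${\cal C}_M$ be given by Theorem~\ref{thm:touch} with $r=1$. For $\tau = M-1,\ldots,1$, we obtain ${\cal C}_\tau$ by applying Theorem~\ref{thm:touch} to $G/{\cal C}_{\tau+1}$ with $r = \rho_\tau/\rho_{\tau+1}$, and taking preimages. Cutting a path into $r$ pieces shows, by induction, that ${\cal C}_\tau$ is $\rho_\tau$-touching in $G$.

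In every cell, we join its subcells along a breadth-first search tree of their quotient. Then we complete this forest into a spanning tree $T_0$ of $G$, with an arbitrary root. At each level, one plus the diameter is multiplied by at most $2r\Gamma+1 \leq 3r\Gamma$. Hence, every cell of ${\cal C}_\tau$ induces a subtree of $T_0$ of diameter at most $R\rho_\tau - 1$. Note also that
\begin{equation}\label{eq:gap}
(R+1)\rho_{\tau'} \leq \rho_\tau/2 \quad \text{whenever } \tau < \tau'.
\end{equation}
A vertex $x$ is {\em near} a cell $C \in {\cal C}_\tau$ if $d_G(x,C) \leq \rho_\tau/2$. The cells of ${\cal C}_\tau$ near $x$ pairwise touch, and so there are at most $q$ of them. By~\eqref{eq:gap}:
\begin{enumerate}[label=(N),leftmargin=*]
\item if a cell of ${\cal C}_\tau$ touches a cell near $x$, then the cell of ${\cal C}_{\tau-1}$ that contains it is near $x$.
\end{enumerate}
We denote by ${\cal D}_i$ and $r_i$ the clustering and the radius of the last step of phase $i$.

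\medskip
{\bf Part 2. Territories.} A {\em territory} is a set of vertices that can only shrink after its creation. Its {\em label} is the step at which it is created. Initially, $V$ is the only territory, with label $0$. During a phase, some vertices leave their territory and become {\em pending}. The {\em origin} of a pending vertex is the territory that contained it when the phase began.

At the first step of a phase, all territories are {\em active}. At any other step $\tau$, we select every pending cell of ${\cal C}_\tau$ that touches no pending cell whose origin has a smaller label than its own origin. For each origin, the selected cells with this origin form a new territory, of label $\tau$, and stop being pending. These new territories are the active ones at step $\tau$.

At every step $\tau$, we then {\em prune} the active territories, which are unions of cells of ${\cal C}_\tau$. Pruning places {\em marks} on these cells, each mark being an index. It also takes into account the {\em reservations} of Part 3. For now, it suffices to know that these are made between phases, and that after phase $i$ an index can only be reserved on whole cells of ${\cal D}_i$. An index $j$ is {\em free} at a cell of ${\cal C}_\tau$ if this cell has no mark $j$, and $j$ was not reserved on it before the current phase. For an active territory $X$, let $X_j$ be the subgraph of $G/{\cal C}_\tau$ induced by the cells of $X$ at which $j$ is free. Set
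$$\eta = \frac 1 {2\Lambda Mkq\log n}, \qquad D = 2\lceil 2\eta^{-1}\ln(2qn) \rceil = {\cal O}_m(\Lambda\log^2 n).$$
While some component of some $X_j$ has diameter more than $D$, we make a {\em cut}: we put the mark $j$ on a layer of a breadth-first search in this component, chosen as in Claim~\ref{cl:cuts}. As soon as a cell has $m$ marks, it leaves $X$ and becomes pending.

Let $u(x)$ be the number of cuts made so far, over all steps, that marked a cell near $x$. We control it by region growing~\cite{Awe85}, with a charge to the smaller side as in decremental low-diameter decompositions~\cite{CZ20}.

\begin{claim}\label{cl:cuts}
The cuts can be chosen so that $u(x) \leq m^2$ for every vertex $x$, at all times.
\end{claim}

\begin{proof}
Let $\Phi = \sum_x \Lambda^{u(x)}$, which is initially $n$. It suffices to keep $\Phi \leq 2n$. Give a cell $C$ the weight $\omega(C) = \sum_{x \text{ near } C}\Lambda^{u(x)} \geq 1$. The cells of one step have total weight at most $q\Phi$. Marking a set $L$ of cells increases $\Phi$ by at most $\Lambda\omega(L)$.

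Suppose that $\Phi \leq 2n$, and take two cells at distance more than $D$ in a component of $X_j$. The balls of radius $D/2$ around them in $X_j$ are disjoint. Consider the center of the lighter ball. Since $(1+\eta)^{D/2} > 2qn$, there is a $t<D/2$ such that the layer $L$ at distance $t+1$ from this center and the ball $B$ of radius $t$ satisfy $\omega(L) \leq \eta\,\omega(B)$. We mark $L$. The rest $B'$ of the component contains the heavier ball, and so $\omega(L) \leq \eta\min\{\omega(B),\omega(B')\}$.

We charge this cut to whichever of $B,B'$ has fewer cells. For a fixed step and a fixed index, a cell is charged at most $\log n$ times, because the size of its component is at least halved each time. Weights never decrease. Therefore, after any cut,
$$\Phi - n \leq \Lambda\eta \cdot Mk \cdot \log n \cdot q\Phi = \Phi/2. \qedhere$$
\end{proof}

We say that $x$ {\em sees} a territory if its label is $0$, or if at its creation it contained a cell near $x$.

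\begin{claim}\label{cl:territories}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item Two different territories with label $\tau$ are at distance more than $\rho_\tau$ from each other.
\item No vertex is pending after the first $m+1$ steps of a phase.
\item Every vertex sees at most $m+1$ territories.
\end{enumerate}
\end{claim}

\begin{proof}
We prove (a) by induction on $\tau$. Suppose that two selected cells with different origins touch. These origins were adjacent territories when the phase began, and so they have different labels. But then one of the two cells was not selected. Hence, no two territories created at step $\tau$ have touching cells, and (a) follows because ${\cal C}_\tau$ is $\rho_\tau$-touching.

Fix a vertex $x$. Let $e_\tau$ be the number of territories that lose a cell near $x$ at step $\tau$. Each such loss requires $m$ cuts, made in this territory at this step, that count towards $u(x)$. By Claim~\ref{cl:cuts}, we get $\sum_\tau e_\tau \leq m$.

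Let $\Pi_\tau$ be the set of origins of the cells of ${\cal C}_\tau$ that are near $x$ and pending at the end of step $\tau$. If $\tau$ is the first step of its phase, then $|\Pi_\tau| \leq e_\tau$. Otherwise, $\Pi_\tau \subseteq \Pi_{\tau-1}$ by (N), and we call $\tau$ {\em busy} if $\Pi_{\tau-1} \neq \emptyset$. Suppose that $\tau$ is busy and $e_\tau = 0$. Take an origin of smallest label in $\Pi_{\tau-1}$. By (N), every pending cell near $x$ with this origin is selected at step $\tau$, and none of them becomes pending again. So, $\Pi_\tau \neq \Pi_{\tau-1}$. By induction, for every step $\tau$ of a phase with first step $\tau_0$,
$$|\{\text{busy steps in } [\tau_0,\tau]\}| + |\Pi_\tau| \leq e_{\tau_0} + \ldots + e_\tau.$$
If $x$ were pending after step $\tau_0+m$, then the left-hand side would be at least $m+1$ for $\tau = \tau_0+m$. This proves (b). The inequality also shows that at most $m$ steps are busy in total. By (N), a territory with a positive label that $x$ sees is created at a busy step. By (a), there is at most one such territory per step. This proves (c).
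\end{proof}

Let $X(i)$ be the vertex-set of a territory $X$ at the end of phase $i$; it is empty if $X$ does not exist yet. By Claim~\ref{cl:territories}(b), the nonempty sets $X(i)$ form a partition ${\cal T}_i$ of $V$. This partition refines ${\cal T}_{i-1}$, where ${\cal T}_0 = \{V\}$. If $X(i) \neq \emptyset$, then $X$ is active at exactly one step $\tau(X,i)$ of phase $i$, which is not the last one. We call the cells of ${\cal C}_{\tau(X,i)}$ contained in $X(i)$ the {\em cells of $X(i)$}. Each has fewer than $m$ marks. For an index $j$, the {\em $j$-cores} of $X(i)$ are the components of $X_j$ at the end of this step, viewed as sets of vertices. Different $j$-cores of $X(i)$ have no touching cells, and so they are at distance more than $r_i$.

\medskip
{\bf Part 3. Feeders.} We now join different territories. The following is done right after the last phase of a window $W_a$, once for every type $(h,\beta,\epsilon)$ such that $h$ is the height of $W_a$.

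A vertex is a {\em host} if bit $\beta$ of the label of its territory in ${\cal T}_a$ equals $\epsilon$, and a {\em guest} otherwise. For $i \in W_a$, every member of ${\cal T}_i$ or of ${\cal D}_i$ consists of hosts only or of guests only. A guest cell $C \in {\cal D}_i$ {\em reaches} a territory $Y$ if $Y(i)$ consists of hosts, is adjacent to $C$, and lies in the same member of ${\cal T}_{a^-}$ as $C$. We call {\em bricks} the cells of ${\cal D}_i$ for the last phase $i$ of $W_a$.

For each territory $Y$, we build disjoint sets of guests, called {\em $Y$-feeders}. We go through the phases $i \in W_a$ from the last to the first, and we consider every $C \in {\cal D}_i$ that reaches $Y$. If $C$ contains no $Y$-feeder yet, then we choose an edge $vz$ with $v \in C$ and $z \in Y(i)$. The brick of $v$ becomes a new $Y$-feeder, with {\em anchor} $vz$. In either case, we then enlarge the $Y$-feeders inside $C$ along edges of $T_0$, one brick at a time, until they partition $C$. The following hold.
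\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item A feeder with anchor $vz$ is a union of bricks. It induces a subtree of $T_0$, and it lies in one cell of ${\cal D}_a$. It lies in the same member of ${\cal T}_{a^-}$ as $z$.
\item If $C \in {\cal D}_i$ reaches $Y$, then every vertex of $C$ belongs to a $Y$-feeder whose anchor $vz$ satisfies $v \in C$ and $z \in Y(i)$.
\item For a fixed type, every vertex $x$ belongs to at most $m+1$ feeders, over all windows.
\end{enumerate}
Property (F1) is immediate, and (F2) holds because $Y$ only shrinks. For (F3), let $x$ lie in a cell of ${\cal D}_i$ that reaches $Y$. Then $d_G(x,Y(i)) \leq Rr_i$, and so $x$ sees $Y$ by~\eqref{eq:gap}. Furthermore, $x$ and $Y(i)$ lie in different members of ${\cal T}_a$. By (W1), no cell containing $x$ reaches $Y$ in a later window of the same height. We conclude by Claim~\ref{cl:territories}(c).

Next, every feeder $Q$ {\em reserves} at most $s$ indices of the current type, at all of its vertices. By (F3), at most $(m+1)s$ indices of one type are ever reserved at a vertex. We require that:
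\begin{enumerate}[label=(F\arabic*),leftmargin=*,start=4]
\item No index is reserved twice at the same vertex.
\item Let $Q$ be a $Y$-feeder with anchor $vz$, and let $i \in W_a$ be such that $z \in Y(i)$. For every cell $C$ of $Y(i)$ near $z$, one of the indices reserved by $Q$ is free both at $C$ and at the cell of $Y(i)$ that contains $z$.
\end{enumerate}
We handle the feeders by nondecreasing depth of their top vertex in $T_0$. Since they are subtrees, any feeder of $W_a$ that is handled before $Q$ and meets $Q$ contains the top vertex of $Q$. By (W1) and (F1), the reservations of this type from earlier windows are the same at all vertices of $Q$. So, for (F4) it suffices to avoid the indices already reserved at the top vertex. This leaves at least $8(m+1)s$ indices.

There are at most $Sq$ requirements in (F5). At a cell of $Y(i)$, at most $m+(m+1)s \leq 2(m+1)s$ indices of the type are not free. Hence, each requirement is met by at least half of the remaining indices. We repeatedly reserve an index that meets at least half of the unmet requirements. As $2^s > Sq$, at most $s$ indices are needed.

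\medskip
{\bf Part 4. The tree of an index.} Fix an index $j$, of type $(h,\beta,\epsilon)$. From here to the end of this part, windows have height $h$, and hosts and feeders refer to this type. A {\em $j$-feeder} is a feeder that reserved $j$. By (F4), the $j$-feeders are pairwise disjoint.

Let $i \in W_a$, and let $Z$ be a $j$-core of a host territory $X(i)$. The {\em seed} of $Z$ is the union of $Z$ and of the following sets: for every $j$-feeder $Q$ of $W_a$ whose anchor $vz$ has $z \in Z$, the intersection of $Q$ with the cell of ${\cal D}_i$ that contains $v$. This intersection is a subtree of $T_0$ containing $v$. A phase outside all windows of height $h$ has no seeds. The seeds of one phase are disjoint. For every step $\tau$ of phase $i$, we have $R\rho_\tau \leq A^{m+2}r_i \leq \Lambda r_i$. So, a seed of phase $i$ induces a connected subgraph of diameter at most
$$(D+3)\Lambda r_i \leq \delta_i/2, \qquad \text{where } \delta_i := \Lambda^3r_i.$$
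Note that $\delta_{i+1} \leq r_i$ for $i<S$.

\begin{claim}\label{cl:nested}
There are clusterings ${\cal P}_1,\ldots,{\cal P}_S$, each refining the previous one, such that ${\cal P}_i$ has diameter at most $\delta_i$ and every seed of phase $i$ lies in one cell of ${\cal P}_i$.
\end{claim}

\begin{proof}
Let ${\cal P}_{S+1}$ be the partition into singletons. We obtain ${\cal P}_i$ from ${\cal P}_{i+1}$ by merging, for every seed of phase $i$, all the cells that meet it. By induction, the cells of ${\cal P}_{i+1}$ have diameter at most $r_i$. It suffices to prove that each cell $\Omega$ of ${\cal P}_{i+1}$ meets at most one seed of phase $i$. Indeed, a merged cell then has diameter at most $\delta_i/2+2r_i \leq \delta_i$. We may assume that $i$ lies in a window $W_a$, and that $\Omega$ is not a singleton. Then $\Omega$ is a union of seeds of later phases whose intersection graph is connected.

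Define the {\em zone} of a host territory $X(i)$ as follows. It contains the vertices of $X(i)$ at which $j$ was not reserved before $W_a$, and the $j$-feeders of $W_a$ whose anchor ends in $X(i)$. Zones are disjoint, and every seed of phase $i$ lies in the zone of its territory. We show that every seed $\Sigma$ of a later phase has two properties:
\begin{enumerate}[label=(\roman*)]
\item $\Sigma$ is contained in one zone, or it is disjoint from all zones;
\item if $\Sigma$ meets a $j$-feeder of $W_a$ with anchor $vz$, then $z \in \Sigma$.
\end{enumerate}
Suppose first that the phase of $\Sigma$ is in $W_a$. Its core lies in a host territory $X(i)$, and it avoids the earlier reservations of $j$. The rest of $\Sigma$ lies in $j$-feeders anchored in this core. This gives (i) and (ii).

Suppose now that the phase of $\Sigma$ is in a later window $W_b$. Then $\Sigma$ avoids every vertex at which $j$ was reserved before $W_b$: its core does so by definition, and its feeders by (F4). In particular, it avoids the $j$-feeders of $W_a$, which gives (ii). By (F1), $\Sigma$ lies in one member of ${\cal T}_{b^-}$. By (W1), it therefore lies in one member of ${\cal T}_i$. If this member consists of hosts for $W_a$, then $\Sigma$ lies in its zone. Otherwise, $\Sigma$ is disjoint from all zones. This gives (i).

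Properties (i) and (ii) pass from these seeds to $\Omega$. Suppose that $\Omega$ meets two seeds of phase $i$. By (i), their cores are in the same territory. By (ii), $\Omega$ meets both cores. These cores are at distance more than $r_i$, a contradiction.
\end{proof}

We let $T_j$ be the spanning tree given by Lemma~\ref{lem:tree} for these clusterings.

\medskip
{\bf Part 5. Distortion.} Let $x \neq y$ be two vertices, and let $d = d_G(x,y)$. We have $r_1 \geq \Lambda^{3(S-1)} \geq n$ and $r_S = 1$. Let $i$ be the last phase such that $r_i \geq d$. Two consecutive values of $r_i$ differ by a factor $\lceil \Lambda^3 \rceil A^{m+1} \leq 2\Lambda^4$, and so $r_i \leq 2\Lambda^4d$. We claim that, for some index $j$, the vertices $x$ and $y$ lie in the same seed of phase $i$.

Suppose first that $x,y$ lie in the same territory $X(i)$. Consider the window $W_i$, and a type of the same height for which $X(i)$ consists of hosts. The cells of $X(i)$ containing $x$ and $y$ touch. At most $4(m+1)s$ indices of this type fail to be free at one of these two cells. For any other index $j$ of the type, $x$ and $y$ lie in the same $j$-core.

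Otherwise, let $\sigma \leq i$ be the first phase such that ${\cal T}_\sigma$ separates $x$ from $y$, and let $a$ be given by (W2). Then $x,y$ lie in the same member of ${\cal T}_{a^-}$, and in different territories of ${\cal T}_a$. Since $d \leq r_i$, these two territories have different labels by Claim~\ref{cl:territories}(a). So, there is a type, with the height of $W_a$, for which $x$ is a guest and $y$ is a host. Let $y \in Y(i)$, and let $C$ be the cell of ${\cal D}_i$ containing $x$. As ${\cal D}_i$ is $r_i$-touching, $C$ is adjacent to the cell of ${\cal D}_i$ containing $y$. Thus, $C$ reaches $Y$. By (F2), $x$ belongs to a $Y$-feeder $Q$ whose anchor $vz$ has $v \in C$ and $z \in Y(i)$. By~\eqref{eq:gap},
$$d_G(z,y) \leq Rr_i + r_i \leq \rho_{\tau(Y,i)}/2.$$
So, the cell of $Y(i)$ containing $y$ is near $z$, and it touches the one containing $z$. By (F5), $Q$ reserved an index $j$ that is free at both cells. Then $y$ and $z$ lie in the same $j$-core. The seed of this core contains $Q \cap C$, and hence it contains $x$.

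In both cases, Claim~\ref{cl:nested} and Lemma~\ref{lem:tree} give
$$d_{T_j}(x,y) \leq \delta_i(\log n)^{{\cal O}(S)} \leq 2\Lambda^7(\log n)^{{\cal O}(S)}d \leq \Lambda^8d = (2n)^{8/m^2}d. \qedhere$$
\end{proof}

\subsection{Application to the optimal exponent}\label{sec:exponent}

We use the following lower bound.

\begin{lemma}[\cite{CHTX26}]\label{lem:lower}
For every $k \geq 3$ and every sufficiently large $n$, there is an $n$-point metric space for which every system of $k$ dominating trees has distortion $\Omega_k(n^{1/(k-1)^2})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:unweighted} and Lemma~\ref{lem:weights}, every connected weighted $n$-vertex graph embeds in ${\cal O}(m\log^3 m)$ spanning trees with distortion ${\cal O}_m(n^{32/m^2})$. If $k$ exceeds some absolute constant, then we can choose $m = \Omega(k/\log^3 k)$ so that at most $k$ trees are used. For smaller $k$, a minimum spanning tree has distortion less than $n$, and it suffices to take $C$ large enough. Finally, view the space of Lemma~\ref{lem:lower} as a complete weighted graph. Its spanning trees are dominating, and so $\theta(k) \geq 1/(k-1)^2$.
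\end{proof}

To summarize, for every $k \geq 3$,
$$\frac 1 {(k-1)^2} \leq \theta(k) \leq {\cal O}\left(\frac{\log^6 k}{k^2}\right).$$
Thus, requiring the trees to be subgraphs costs at most a polylogarithmic factor in their number, as far as the worst-case exponent is concerned. We do not know whether $\theta(k) = \Theta(1/k^2)$. Our three logarithmic factors in the number of trees come from the heights of the windows, the bits of the labels, and the $s$ indices reserved by a feeder. We also made no attempt to optimize the hidden constant, which grows quickly with $k$.

\end{document}
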